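\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\ShvCat}{\mathsf{ShvCat}}
\newcommand{\Mod}{\mathsf{Mod}}
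\newcommand{\PrL}{\mathsf{Pr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{$1$-Affineness of Derived Algebraic Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Noetherian derived algebraic stacks are $1$-affine, with no
hypothesis on the diagonal, the characteristic or the higher homotopy sheaves.
We show that $1$-affineness depends only on the classical truncation, and we
characterize it by three conditions on automorphism groups. In characteristic
zero, a Noetherian derived algebraic stack is $1$-affine if and only if its
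stabilizers are affine. This proves a conjecture of Gaitsgory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Some history}
A module over a ring is the same thing as a quasi-coherent sheaf on its
spectrum. One categorical level higher, a stack $Y$ is called \emph{$1$-affine}
if a module category over $\QCoh(Y)$ is the same thing as a quasi-coherent
sheaf of categories on $Y$. On such a stack, linear categories can be
constructed and compared on an atlas.

The notion is due to Gaitsgory \cite{Gai}, who was motivated by the geometric
Langlands program. Over a field of characteristic zero, he proved that a
quasi-compact derived algebraic stack, locally almost of finite type and with
affine diagonal, is $1$-affine provided that it is \emph{eventually
coconnective} \cite[Thm.~2.2.6]{Gai}. This proviso means that $\pi_i\oO_Y=0$
for $i\gg0$. Directly after the theorem, he conjectured that it can be dropped.

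Stefanich \cite{Ste23} later proved an analogue of $1$-affineness for
categories with a complete $t$-structure. The tensor product formula for stable
categories that he deduces from it still requires truncated structure sheaves.
Descendability of an atlas in the sense of Mathew \cite{Mat}, a closely related
property, was established by Hall \cite{Hal} for classical stacks of finite
cohomological dimension and was studied further by Jiang \cite{Jia}.

The result closest to ours is also due to Stefanich \cite{Ste25}. For a
Noetherian algebraic stack with quasi-affine diagonal, he showed that
$1$-affineness, dualizability of $\QCoh(Y)$ and several other categorical
properties hold exactly when the reduced identity component of each stabilizer
in positive characteristic is a torus. The same condition had appeared in the
study of compact generation \cite{HNR,AHHR}.

To our knowledge, two cases have remained open: stacks with unbounded structure
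sheaf, which are the subject of Gaitsgory's conjecture, and stacks whose
diagonal is not quasi-affine. We settle both.

\subsection*{Statement of results}
Let $Y$ be a derived algebraic stack whose classical truncation $Y_\cl$ is
Noetherian. We assume nothing about the sheaves $\pi_i\oO_Y$ for $i>0$. Our
first result says that they play no role.

\begin{theorem*}[Theorem~\ref{thm:truncation}]
The following are equivalent.
\begin{enumerate}
\item $Y$ is $1$-affine.
\item $Y_\cl$ is $1$-affine.
\item $Y$ has affine stabilizers and $\QCoh(Y)$ is dualizable.
\item $Y$ has affine stabilizers and countable products in $\QCoh(Y_\cl)$ have
finite cohomological dimension.
\end{enumerate}
\end{theorem*}

Condition (iv) is a numerical bound. Since the bound is the same for every
sheaf on $Y_\cl$, it survives the passage up an infinite Postnikov tower. It
can also be tested by classical geometry, which leads to our second result.

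\begin{theorem*}[Theorem~\ref{thm:classification}]
The stack $Y$ is $1$-affine if and only if the following three conditions hold.
\begin{enumerate}
\item[(A)] The stabilizers of $Y$ are affine.
\item[(B)] No stabilizer at a geometric point of positive characteristic
contains $\Ga$.
\item[(C)] Let $R$ be a discrete valuation ring of characteristic $p>0$, and
let $\gamma$ be an automorphism of a point $\Spec R\to Y$ with $\gamma^p=1$. If
$\gamma$ is trivial over the fraction field of $R$, then $\gamma$ is trivial.
\end{enumerate}
\end{theorem*}

Condition (C) is automatic when the diagonal is separated, so Stefanich's
criterion extends to that generality. Beyond it the criterion fails: there are
Deligne--Mumford stacks which are not $1$-affine (Example~\ref{ex:DM}). In
characteristic zero, both (B) and (C) are empty.

\begin{corollary*}[Corollary~\ref{cor:Gaitsgory}]
If $Y$ is defined over $\QQ$, then it is $1$-affine if and only if its
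stabilizers are affine. In particular, Gaitsgory's conjecture holds.
\end{corollary*}

\subsection*{Future directions}
Our arguments use coherent approximation and Noetherian induction, and we do not
treat non-Noetherian stacks. We also leave open the case of higher Artin
stacks, where the examples in \cite[\S2.5]{Gai} show that the higher homotopy
groups must enter the answer.

\subsection*{Layout of the paper}
In \S\ref{sec:descent} we reduce $1$-affineness to the vanishing of one colimit
in $\QCoh(Y)$. In \S\ref{sec:products} we relate this vanishing to products and
compare $Y$ with $Y_\cl$. The classification is proved in
\S\ref{sec:classification}, and \S\ref{sec:applications} contains consequences
and examples.

\subsection*{Notation and conventions}
Categories are $\infty$-categories and functors are derived. A \emph{stack} is
a derived algebraic $1$-stack, locally modelled on animated rings. Its diagonal
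is not assumed to be separated. A stack $Y$ is \emph{Noetherian} if $Y_\cl$ is
quasi-compact, quasi-separated (qcqs) and locally Noetherian. Stabilizers are
those of $Y_\cl$. \emph{Representable} means representable by algebraic spaces.
An \emph{atlas} is a smooth surjection from an affine scheme.

Indexing is homological, and a \emph{sheaf} is an object of
$\QCoh(Y)^\heartsuit$. We write $\Hom$ for mapping spectra and $\iHom$ for the
internal Hom of $\QCoh(Y)$. The $t$-structure on $\QCoh(Y)$ is left and right
complete \cite[Ch.~3, Cor.~1.5.7]{GR}. Left completeness has two consequences
that we use often.
\begin{enumerate}
\item[(L1)] If $M_k$ is $k$-connective for all $k\geq0$, then
$\bigoplus_kM_k\simeq\prod_kM_k$.
\item[(L2)] If $(M_k)_{k\geq0}$ is a tower with $M_{-1}=0$ and
$\fib(M_k\to M_{k-1})$ is $(m+k)$-connective for all $k\geq0$, then $\lim M_k$
is $m$-connective.
\end{enumerate}

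We write $\PrL$ for the category of presentable stable categories and
colimit-preserving functors, with Lurie's tensor product. Dualizability of a
category refers to $\PrL$.

\section{Sheaves of categories and descent}\label{sec:descent}

This section contains the formal part of the argument. We recall the basic
definitions, show that affine stabilizers are necessary, and give a criterion
for $1$-affineness in terms of an atlas.

\subsection{Global sections}
Following \cite{Gai}, put
\[
\ShvCat(Y)=\lim_{S\to Y}\Mod_{\QCoh(S)}(\PrL),\qquad
\Gamma(X,\cC)=\lim_{S\to X}\cC(S),
\]
where $S$ ranges over affine schemes, $\cC\in\ShvCat(Y)$, and $X$ is a stack
over $Y$. The unit $\unit$ is given by $S\mapsto\QCoh(S)$. There is an
adjunction
\[
\Loc\colon\Mod_{\QCoh(Y)}(\PrL)\rightleftarrows\ShvCat(Y)\colon\Gamma(Y,-),
\]
with $\Loc(C)(S)=C\otimes_{\QCoh(Y)}\QCoh(S)$.

\begin{definition}
The stack $Y$ is \emph{$1$-affine} if $\Loc$ is an equivalence.
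\end{definition}

We use two known facts. Sheaves of categories satisfy \'etale, and hence
smooth, descent (\cite[\S1.5]{Gai}, \cite[App.~D]{SAG}). Every qcqs algebraic
space is $1$-affine (\cite[Thm.~2.1.1]{Gai}, \cite[Thm.~10.2.0.2]{SAG}).

For $h\colon X\to Y$ and $\cC\in\ShvCat(X)$, put
$(h_*\cC)(S)=\Gamma(X_S,\cC)$, where $X_S=X\times_YS$. Base change along a map
of affine schemes amounts to taking modules over an algebra, so it commutes
with limits. Hence $h_*\cC$ is a sheaf of categories, and
$\Gamma(Y,h_*\cC)=\Gamma(X,\cC)$.

\begin{lemma}\label{lem:formal}
Let $h\colon X\to Y$ be a morphism of stacks, with $Y$ $1$-affine.
\begin{enumerate}
\item For $S\to Y$ with $S$ affine,
$\QCoh(X)\otimes_{\QCoh(Y)}\QCoh(S)\simeq\QCoh(X_S)$.
\item If $h$ is representable and qcqs, then $\QCoh(X)$ is dualizable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), evaluate the counit $\Loc\Gamma(Y,h_*\unit)\to h_*\unit$ on $S$.

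For (ii), let $E\in\PrL$. Global sections on a $1$-affine stack commute with
$-\otimes E$, because $\Loc$ does. Applying this to each $X_S$ and then to $Y$
gives $\Gamma(X,\unit\otimes E)\simeq\QCoh(X)\otimes E$. On the other hand,
\[
\Gamma(X,\unit\otimes E)=\lim_{S\to X}\Fun^L(\QCoh(S)^\vee,E)=\Fun^L(D,E),
\]
where $D=\colim\QCoh(S)^\vee$; by descent, a small diagram suffices. Thus
$\Fun^L(D,\mathsf{Sp})\otimes E\to\Fun^L(D,E)$ is an equivalence for all $E$.
So $D$ is dualizable, with dual $\QCoh(X)$.
\end{proof}

\subsection{The role of affine stabilizers}

\begin{proposition}\label{prop:affine}
A $1$-affine Noetherian stack has affine stabilizers.
\end{proposition}

\begin{proof}
Take $\Spec k\to Y$ with $k$ algebraically closed and uncountable, and put
$\Omega=\Spec k\times_Y\Spec k$. By Lemma~\ref{lem:formal}(i), $\oO_\Omega$
generates $\QCoh(\Omega)$. So $\Gamma(\Omega,-)$ is conservative. The same is
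then true for the closed subscheme $G=(\Omega_\cl)^0_\red$.

Suppose that the stabilizer is not affine. Chevalley's theorem gives a
surjection $q\colon G\to B$ onto a non-zero abelian variety, with affine
kernel. The sheaf $q_*\oO_G$ is a countable union of homogeneous vector
bundles. Each of these is an iterated extension of line bundles in
$\mathrm{Pic}^0(B)$ \cite[Thm.~4.17]{Muk}. Choose $L\in\mathrm{Pic}^0(B)$ which
is inverse to none of these countably many line bundles. Then
$\Gamma(G,q^*L)=\Gamma(B,L\otimes q_*\oO_G)=0$, a contradiction.
\end{proof}

Given an atlas $f\colon U\to Y$ of a Noetherian stack, we write
\[
A=f_*\oO_U,\qquad I=\fib(\oO_Y\to A),\qquad Q_n=\cofib(I^{\otimes n}\to\oO_Y).
\]
Since $f$ is representable and qcqs, $f_*$ has finite amplitude and satisfies
base change and the projection formula. The object $Q_n$ is an iterated
extension of the $A$-modules $A\otimes I^{\otimes j}$, for $0\leq j<n$.

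\begin{lemma}\label{lem:atlas}
Let $Y$ be Noetherian with affine stabilizers. Then
$\Mod_A(\Gamma(Y,\cC))\simeq\cC(U)$, naturally in $\cC\in\ShvCat(Y)$.
\end{lemma}

\begin{proof}
We claim that $\Gamma(U_S,-)$ is conservative for every $S=\Spec R\to Y$. By
\cite[Prop.~2.6]{HR}, there are open substacks
$\emptyset=Y_0\subset\dots\subset Y_r=Y$ such that each
$Z_i=(Y_i\setminus Y_{i-1})_\red$ has affine diagonal. Let $M\in\QCoh(U_S)$
satisfy $\Gamma(U_S,M)=0$. This condition is preserved by affine base change on
$S$. By induction on $i$, we may therefore assume that $S$ maps to $Y_i$ and
that $M$ vanishes over $Y_{i-1}$.

Choose finitely many generators of the ideal of $Z_i$ in $\pi_0R$, and let $R'$
be the derived quotient of $R$ by them. As $M$ is supported on their zero
locus, $M=0$ if and only if $M\otimes_RR'=0$. So we may assume that $S_\cl$
maps to $Z_i$.

Cover $f^{-1}(Y_i)$ by principal open subschemes $U_u\subset U$. The classical
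truncation of $U_u\times_YS$ is a fiber product of two affine schemes over
$Z_i$. Hence $U_u\times_YS$ is affine. The sections of $M$ over it are
$\Gamma(U_S,M)[u^{-1}]=0$. Thus $M=0$, which proves the claim.

It follows that $\oO_{U_S}$ is a compact generator, so
$\QCoh(U_S)\simeq\Mod_{A|_S}(\QCoh(S))$. Since $U_S$ is $1$-affine,
\[
\Gamma(U_S,\cC)\simeq\cC(S)\otimes_{\QCoh(S)}\QCoh(U_S)
\simeq\Mod_{A|_S}(\cC(S)).
\]
Now take the limit over $S$.
\end{proof}

\subsection{A criterion}
The next statement is close in spirit to the codescent criterion of
\cite[\S3.3]{Ste25}.

\begin{proposition}\label{prop:criterion}
Let $Y$ be Noetherian with affine stabilizers. If
\[
\colim_n\iHom(I^{\otimes n},\oO_Y)=0,
\]
then $Y$ is $1$-affine.
\end{proposition}

\begin{proof}
Put $D_n=\iHom(Q_n,\oO_Y)$. The hypothesis says that $\colim D_n\simeq\oO_Y$.
In a module category over $\QCoh(Y)$, call an object \emph{nilpotent} if it
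lies in the thick subcategory generated by the $A$-modules. Both $Q_n\otimes c$
and $D_n\otimes c$ are nilpotent for every object $c$.

Let $F\colon C\to C'$ be a morphism of $\QCoh(Y)$-modules which induces an
equivalence on $A$-modules. We show that $F$ is an equivalence. If $c$ is an
$A$-module, then $\Hom(b,c)=\Hom_A(A\otimes b,c)$. So $F$ preserves $\Hom(b,c)$
whenever $c$ is nilpotent. For arbitrary $b$ and $c$, the evaluations
$D_n\otimes Q_n\to\oO_Y$ give maps
\[
\Hom(b,c)\to\lim_n\Hom(b,Q_n\otimes c)\to\lim_n\Hom(D_n\otimes b,c)
\simeq\Hom(b,c).
\]
They are compatible with $F$, and their composite is the identity. Hence
$\Hom(b,c)\to\Hom(Fb,Fc)$ is a retract of an equivalence, and $F$ is fully
faithful. Its essential image is closed under colimits and contains the
nilpotent objects. So it contains every $c'=\colim D_n\otimes c'$.

By Lemma~\ref{lem:atlas}, we have
$\Mod_A(C)\simeq C\otimes_{\QCoh(Y)}\QCoh(U)\simeq\Mod_A(\Gamma(Y,\Loc C))$.
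Thus the unit $C\to\Gamma(Y,\Loc C)$ is an equivalence on $A$-modules, and
therefore an equivalence. The same lemma, together with smooth descent, shows
that $\Gamma(Y,-)$ is conservative. So the adjunction is an equivalence.
\end{proof}

\section{Products and the classical truncation}\label{sec:products}

We now control the objects $\iHom(I^{\otimes n},\oO_Y)$ by one numerical
invariant of $Y_\cl$. This yields our first main theorem.

\subsection{Bounded products}

\begin{definition}
A classical stack $Y$ has \emph{bounded products} if there is an integer $d$
such that the product in $\QCoh(Y)$ of any countable family of sheaves is
$(-d)$-connective.
\end{definition}

This is a form of Roos' axiom AB4*-$d$; compare \cite{HX}. By (L2), applied to
Postnikov towers, countable products of connective objects are then
$(-d)$-connective as well. Consequently, the limit of any tower of
$n$-connective objects is $(n-d-1)$-connective.

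\subsection{A connectivity estimate}
In this subsection and the next, $Y$ is a classical Noetherian stack with an
atlas $f\colon U=\Spec R\to Y$. We call a complex \emph{coherent} if it is
bounded with coherent homology. Mapping out of a coherent complex commutes with
filtered colimits of objects that are uniformly bounded above.

\begin{lemma}\label{lem:approx}
Let $P\in\QCoh(Y)$ have homology in degrees $[a,b]$, and assume that
$\pi_*f^*P$ is countably generated over $R$. Then $P$ is the colimit of a
sequence of coherent complexes with homology in $[a,b]$.
\end{lemma}

\begin{proof}
Every sheaf is the union of its coherent subsheaves \cite[Prop.~15.4]{LMB},
which settles the case $a=b$. In general, write
$P=\fib(\tau_{<b}P\to\pi_bP[b+1])$. By induction, the source and the target of
this map are colimits of sequences of coherent complexes. After passing to a
subsequence in the target, the map is the colimit of a map of sequences. Take
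termwise fibers.
\end{proof}

\begin{proposition}\label{prop:tower}
For every sheaf $N$ and every $n\geq1$, the object $\iHom(I^{\otimes n},N)$ is
the limit of a tower of $n$-connective objects.
\end{proposition}

\begin{proof}
Put $V=U\times_YU$. This is a faithfully flat algebraic space of finite type
over $R$, and $f^*A=\Gamma(V,\oO_V)$. For a discrete $R$-module $M$, the map
$M\to H^0(V,M\otimes\oO_V)$ is injective. Hence $f^*I$ has finite Tor-amplitude,
contained in degrees $\leq-1$. Its homology is countably generated, since it
can be computed from a hypercover of $V$ by affine schemes of finite type over
$R$. It follows that $P=I^{\otimes n}$ has countably generated homology, and
Tor-amplitude in $[-a,-n]$ for some $a$.

Write $P=\colim P_j$ as in Lemma~\ref{lem:approx}, and put $E_j=\iHom(P_j,N)$.
Then $\iHom(P,N)=\lim E_j$. Since $P_j$ is coherent,
$f^*E_j=\Hom_R(f^*P_j,f^*N)$.

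We claim that $f^*P_j\to f^*P$ factors through a perfect complex $K$ with
Tor-amplitude in $[-a,-n]$. Represent $f^*P$ by a complex $F$ in degrees
$[-a,-n]$, with $F_{-n}$ flat and all other terms free. Represent $f^*P_j$ by a
complex $L$ of finite free modules in degrees $\geq-a$, and the map by a chain
map $L\to F$. By Lazard's theorem,
$\operatorname{coker}(L_{-n+1}\to L_{-n})\to F_{-n}$ factors through a finite
free module $K_{-n}$. For $m<-n$, choose successively a finite free summand
$K_m\subset F_m$ which contains the images of $L_m$ and of $K_{m+1}$. This
defines $K$.

The map $K\to f^*P$ factors through some $f^*P_{j'}$. After increasing $j'$,
the composite $f^*P_j\to K\to f^*P_{j'}$ is the transition map. Now
$\Hom_R(K,f^*N)$ is $n$-connective, so $E_{j'}\to E_j$ is zero on $\pi_m$ for
all $m<n$.

Fix $t<n$. Between objects with homology in $[t,n-1]$, a composite of $n-t$
maps that vanish on homology is null. So the tower $\tau_{[t,n-1]}E_j$ is
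pro-zero, and $\lim\tau_{<n}E_j\simeq\lim\tau_{<t}E_j$ has homology in degrees
$<t$. As $t$ is arbitrary, this limit vanishes. Therefore
$\iHom(P,N)\simeq\lim\tau_{\geq n}E_j$.
\end{proof}

\subsection{Two sources of bounded products}
The argument for case (i) below also recovers the Noetherian case of Hall's
theorem that an atlas is descendable \cite[Thm.~7.1]{Hal}.

\begin{proposition}\label{prop:bounded}
A classical Noetherian stack $Y$ has bounded products in each of the following
cases.
\begin{enumerate}
\item $Y$ has finite cohomological dimension.
\item $\QCoh(Y)$ is dualizable.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a map $M'\to M$ \emph{$k$-bounded} if every map from $M$ to a
$k$-connective object restricts to zero on $M'$. We first find $k$-bounded maps
$M''\to M'\to\oO_Y$, for some $k\geq0$, whose composite has a section over $U$.
In case (i), take identity maps.

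In case (ii), the colimit functor $\mathrm{Ind}(\QCoh(Y))\to\QCoh(Y)$ has a
left adjoint \cite[Thm.~21.1.2.10, Prop.~D.7.3.1]{SAG}. So each $M$ is a
filtered colimit of objects $M_\alpha$ with the following property: any map
from $M$ to a filtered colimit, restricted to $M_\alpha$, factors through a
finite stage.

Each $M_\alpha\to M$ is $k$-bounded for some $k$. Otherwise there would be maps
$M\to N_k$, with $N_k$ $k$-connective, all non-zero on $M_\alpha$. By (L1) they
would define a map $M\to\bigoplus N_k$ whose restriction factors through no
finite sum. Since $\oO_U$ is compact, applying this construction twice gives
$M'$ and $M''$.

Now put $n=k+1$. By Proposition~\ref{prop:tower},
\[
\iHom(I^{\otimes n},\oO_Y)=\fib\Bigl(\prod E_j\to\prod E_j\Bigr)
\]
with $E_j$ $n$-connective. The map $M'\to\oO_Y\to\iHom(I^{\otimes n},\oO_Y)$
therefore lifts to $\prod E_j[-1]$, and so it vanishes on $M''$. In other
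words, $M''\otimes I^{\otimes n}\to\oO_Y$ is null. Hence $M''\to\oO_Y$ extends
to a pairing $M''\otimes Q_n\to\oO_Y$.

Let $(N_i)$ be a countable family of sheaves, with product $N$. The map
$M''\otimes N\to N$ factors through $M''\otimes\prod_i(Q_n\otimes N_i)$. Using
the section over $U$, we see that $f^*N$ is a retract of
$f^*\prod_i(Q_n\otimes N_i)$. The object $\prod_i(Q_n\otimes N_i)$ is an
iterated extension of the objects
\[
f_*\prod_if^*(I^{\otimes j}\otimes N_i),\qquad 0\leq j<n.
\]
Products on $U$ are $t$-exact, and $f_*$ and $I\otimes-$ have finite amplitude.
So these objects are bounded below, independently of the family.
\end{proof}

\subsection{Passage between classical and derived}
We return to derived stacks. The technique of lifting a cohomological bound on
$Y_\cl$ through the Postnikov tower is used in \cite{AHPS} for good moduli
spaces; here we apply it to internal Homs.

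\begin{lemma}\label{lem:postnikov}
Let $Y$ be a Noetherian stack such that $Y_\cl$ has bounded products, with
bound $d$. Then $\iHom(I^{\otimes n},\oO_Y)$ is $(n-d-1)$-connective.
\end{lemma}

\begin{proof}
Let $i\colon Y_\cl\to Y$ be the inclusion, and write $\pi_k\oO_Y=i_*N_k$. Since
$f$ is flat, $i^*I$ is the analogue of $I$ for the atlas $U_\cl\to Y_\cl$. The
tower $\iHom(I^{\otimes n},\tau_{\leq k}\oO_Y)$ has limit
$\iHom(I^{\otimes n},\oO_Y)$, and its successive fibers are
\[
i_*\iHom\bigl((i^*I)^{\otimes n},N_k\bigr)[k].
\]
These are $(n-d-1+k)$-connective by Proposition~\ref{prop:tower}. Apply (L2).
\end{proof}

\begin{theorem}\label{thm:truncation}
For a Noetherian stack $Y$, the following are equivalent.
\begin{enumerate}
\item $Y$ is $1$-affine.
\item $Y_\cl$ is $1$-affine.
\item $Y$ has affine stabilizers and $\QCoh(Y)$ is dualizable.
\item $Y$ has affine stabilizers and $Y_\cl$ has bounded products.
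\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:affine} and Lemma~\ref{lem:formal}(ii), (i) implies
(iii).

Assume (iii). The category $\QCoh(Y_\cl)=\Mod_{\pi_0\oO_Y}(\QCoh(Y))$ is
dualizable as a module over the dualizable category $\QCoh(Y)$, hence
dualizable. So (iv) follows from Proposition~\ref{prop:bounded}.

Assume (iv). By Lemma~\ref{lem:postnikov}, the object
$\colim_n\iHom(I^{\otimes n},\oO_Y)$ is $m$-connective for every $m$, so it
vanishes. Proposition~\ref{prop:criterion} gives (i).

Finally, (ii) is equivalent to (iv) by the above, applied to $Y_\cl$.
\end{proof}

\section{The classification}\label{sec:classification}

The aim of this section is to prove the following theorem. Conditions (A), (B)
and (C) are those of the introduction.

\begin{theorem}\label{thm:classification}
A Noetherian stack is $1$-affine if and only if it satisfies \textup{(A)},
\textup{(B)} and \textup{(C)}.
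\end{theorem}

By Theorem~\ref{thm:truncation}, we may assume throughout this section that all
stacks are classical. Recall that an affine algebraic group $G$ over an
algebraically closed field contains no $\Ga$ if and only if $G^0_\red$ is a
torus \cite[Lem.~4.1]{HNR}.

We also use \cite[Thm.~2.1]{HR}: a Noetherian stack with affine stabilizers has
finite cohomological dimension if its stabilizers in positive characteristic
are \emph{nice}. Here nice means an extension of a finite \'etale group, of
order prime to the characteristic, by a group of multiplicative type.

\subsection{Two obstructions}
The first obstruction is known from \cite{Ste25}, and is parallel to
\cite[Prop.~3.1]{HNR}. We include a proof.

\begin{lemma}\label{lem:Ga}
Over a field $k$ of characteristic $p>0$, the stack $B\Ga$ does not have
bounded products.
\end{lemma}

\begin{proof}
Use the atlas $\Spec k$. Then $A=k[x]=\colim V_r$, where $V_r$ consists of the
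polynomials of degree $<p^r$. Let $G_r\subset\Ga$ be the $r$-th Frobenius
kernel. As a $G_r$-module, $V_r\simeq\oO(G_r)$ is projective. Its invariant
linear forms are the multiples of the coefficient of $x^{p^r-1}$, and they
vanish on $V_{r-1}$.

So $\Hom_{G_r}(V_r,k)\to\Hom_{G_r}(V_{r-1},k)$ is a map from a discrete to a
coconnective complex of $\Ga/G_r$-modules which is zero on $\pi_0$. It is
therefore null. Taking $\Ga/G_r$-cohomology, we find that the tower
$\Hom_{\Ga}(V_r,k)$ has null transition maps. Thus $\Hom(A,\oO)=0$.

Every $A\otimes M$ is a sum of shifts of $A$. Hence $\iHom(Q_n,\oO)=0$, and
$\iHom(I^{\otimes n},\oO)\simeq\oO$ for all $n$. By Lemma~\ref{lem:postnikov},
products are not bounded.
\end{proof}

\begin{lemma}\label{lem:nonsep}
Let $Y$ be a Noetherian stack for which \textup{(C)} fails. Then there is a
representable morphism $X\to Y$ such that $X$ is Noetherian and does not have
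bounded products.
\end{lemma}

\begin{proof}
Let $R$ and $\gamma\neq1$ violate (C). We may assume that $R$ is complete, with
uniformizer $t$, fraction field $K$ and residue field $k$. Let $E$ be the
scheme-theoretic closure of the generic unit section in the automorphism group
space over $R$. This is a flat, quasi-finite subgroup with trivial generic
fiber, and $\gamma\in E(R)$. Put $X=BE$.

Choose an affine scheme which is \'etale over $E$ and isomorphic to it over
$k$. Let $H$ be its finite part over $R$. For every finite $R$-scheme $S$,
Hensel's lemma gives $H(S)=E(S)$. So $H$ is a finite flat group scheme, and
$H\to E$ is an \'etale homomorphism. The generic fiber $H_K$ is \'etale. Since
$H$ is separated, $\gamma$ gives an element of order $p$ in $H(K)$.

The morphism $g\colon BH\to X$ is flat and is an isomorphism over each $R/t^i$.
Hence $\oO_X/t^i\simeq g_*(\oO_{BH}/t^i)$. Products on $BH$ are computed on
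underlying modules, because $H$ is finite and flat. Therefore
\[
\prod_i\oO_X/t^i\simeq g_*\Lambda,
\]
where $\Lambda=\prod_iR/t^i$ carries the trivial action. By flat base change,
the restriction of $g_*\Lambda$ to $\Spec K\subset X$ has cohomology
$H^*(H_K,K)\otimes_K\Lambda_K$. We have $\Lambda_K\neq0$. Also $H^*(H_K,K)$ is
non-zero in infinitely many degrees, since $p$ divides the order of $H_K$.
\end{proof}

\subsection{Gluing}
We will prove the converse by Noetherian induction, adding one stratum at a
time.

\begin{lemma}\label{lem:gluing}
Let $j\colon V\to Y$ be an open immersion of Noetherian stacks, with reduced
complement $Z$. Let $g\colon W\to Y$ be a flat morphism from a Noetherian stack
which is an isomorphism over $Z$. Assume that $g_*$ has finite amplitude on
sheaves. If $V$ and $W$ have bounded products, then so does $Y$.
\end{lemma}

\begin{proof}
By flatness, $g$ is an isomorphism over every thickening of $Z$. A sheaf $N$
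supported on $Z$ is a filtered union of sheaves on such thickenings, so
$N\simeq g_*g^*N$. As $g_*$ preserves products, products of such sheaves are
uniformly bounded below.

For an arbitrary sheaf $N$, the fiber of $N\to j_*j^*N$ has homology supported
on $Z$, in a range of degrees independent of $N$. Finally, $j_*$ preserves
products and has finite amplitude.
\end{proof}

The next lemma supplies $W$ for strata of characteristic zero.

\begin{lemma}\label{lem:primes}
If a Noetherian stack $Y$ satisfies \textup{(A)} and \textup{(B)}, then
$Y[1/m]$ has finite cohomological dimension for some integer $m\geq1$.
\end{lemma}

\begin{proof}
It suffices to show that non-nice stabilizers occur in only finitely many
positive characteristics. By Noetherian induction, we need only check this on a
non-empty open substack of an integral $Y$. We may assume that the generic
point has characteristic zero.

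Choose a flat morphism of finite type $S\to Y$, with $S$ an integral affine
scheme, such that the generic stabilizer over $S$ either contains $\Ga$ or is
an extension of a finite constant group by a split torus. After shrinking $S$,
the same description holds over all of $S$. In the first case, $S$ has no point
of positive characteristic, by (B). In the second, the stabilizers are nice
except at the primes dividing the order of the finite group. The image of $S$
is the required open substack.
\end{proof}

\subsection{Neighborhoods in positive characteristic}
We recall the local structure theory of \cite{AHHR}. A stack is
\emph{fundamental} if it is affine over some $B\mathrm{GL}_n$, and
\emph{linearly fundamental} if it is also cohomologically affine. An
\emph{\'etale neighborhood} of a substack is a qcqs \'etale morphism, not
necessarily representable, which is an isomorphism over that substack. Let $X$
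be Noetherian with affine stabilizers.
\begin{enumerate}
\item[(S1)] Let $\cG$ be a residual gerbe of $X$ of characteristic $p>0$, let
$T$ be a split torus, and let $B_kT\to\cG$ be syntomic. Then this morphism
extends to a syntomic morphism $[\Spec B/T]\to X$, whose fiber over $\cG$ is
$B_kT$.
\item[(S2)] Let $X_0\subset X$ be a closed, linearly fundamental substack of
characteristic $p>0$. Then the \'etale neighborhoods of $X_0$ have a limit
$X^h$, the \emph{henselization}, and $(X^h,X_0)$ is a henselian pair.
Fundamental neighborhoods are cofinal. If $X\to X'$ is representable on $X_0$
and $X'$ has affine diagonal, then the fundamental neighborhoods that are
affine over $X'$ are also cofinal.
\end{enumerate}
Statement (S1) is \cite[Thms.~1.4 and 1.6]{AHHR}; the nice group scheme
provided there becomes a split torus on an \'etale neighborhood. Statement (S2)
is \cite[Thms.~1.5 and 1.7]{AHHR}, together with the fact that a fundamental
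limit along affine morphisms is fundamental at a finite stage.

A pair $(C,C_0)$ is henselian if, for every finite $C'\to C$, the open and
closed subsets of $C'$ correspond bijectively to those of $C'\times_CC_0$. Then
every non-empty closed subset of $C$ meets $C_0$.

Suppose that $C'\to C$ is representable, separated, quasi-finite, and finite
over $C_0$. By Zariski's main theorem \cite[Thm.~16.5]{LMB}, there is a unique
open and closed substack of $C'$ which is finite over $C$ and contains the
preimage of $C_0$. We call it the \emph{finite part}. In particular, a
separated representable \'etale neighborhood of $C_0$ has a unique section.
Together with (S2), this gives a way to recognize henselizations.
\begin{enumerate}
\item[(S3)] Let $X''$ be a fundamental \'etale neighborhood of $X_0$. Let $C$
be a cofiltered limit of separated representable \'etale neighborhoods of $X_0$
in $X''$. If $(C,X_0)$ is henselian, then $C\simeq X^h$.
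\end{enumerate}
Indeed, $C$ and $X^h$ are both limits of such neighborhoods, and each maps
uniquely to every one of them.

\begin{proposition}\label{prop:nbhd}
Let $Y$ be a Noetherian stack satisfying \textup{(A)} and \textup{(B)}, and let
$Z\subset Y$ be an integral closed substack of characteristic $p>0$. After
removing from $Y$ a proper closed subset of $Z$, there is a flat morphism
$g\colon W\to Y$ with the following properties.
\begin{enumerate}
\item $g$ is an isomorphism over $Z$, and every point of $W$ specializes to a
point over $Z$.
\item $W$ is Noetherian with affine diagonal, and there is a finite flat
surjection $[\Spec B/T]\to W$, with $T$ a split torus.
\item The relative inertia of $g$ is unramified over $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $Z$ is a gerbe over an integral affine scheme. Let $\cG$ be
its generic residual gerbe. By (A) and (B), there is a finite extension $k$ of
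its residue field and a $k$-point whose stabilizer contains a split torus $T$
with finite quotient. The morphism $B_kT\to\cG$ is finite and syntomic. By
(S1), it extends to a flat morphism $X=[\Spec B_1/T]\to Y$ of finite type.

The morphism $X_0=X\times_YZ\to Z$ is finite and surjective over the
non-vanishing locus of some non-zero function on $Z$. The pullback of this
function to $X_0$ lifts to $B_1^T$. Inverting the lift and shrinking $Z$, we
may assume that $X_0\to Z$ is finite, flat and surjective.

Let $M=\Spec B_1^T$, and let $M^h$ be its henselization along the image of
$X_0$. The stack $X\times_MM^h=[\Spec B/T]$ is Noetherian, and it forms a
henselian pair with $X_0$ \cite[\S3]{AHR}. By (S3), it is $X^h$.

Let $X^{[n]}$ be the $(n+1)$-fold fiber product of $X$ over $Y$, and let
$X_0^{[n]}$ be its restriction to $Z$. The latter is finite over $X_0$, hence
linearly fundamental. Let $R_n$ be the henselization of $X^{[n]}$ along
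$X_0^{[n]}$. By functoriality, the $R_n$ form a simplicial stack with
$R_0=X^h$.

We claim that every projection $R_n\to X^h$ is finite and flat. By (S2), choose
a fundamental \'etale neighborhood $X''$ of $X_0^{[n]}$ which is affine over
$X$ through this projection. The quasi-finite locus of $X''\times_XX^h\to X^h$
is open and contains $X_0^{[n]}$. Its finite part is flat over $X^h$, and forms
a henselian pair with $X_0^{[n]}$. Being quasi-compact and open in
$X''\times_XX^h$, it is a limit of quasi-affine \'etale neighborhoods in $X''$.
By (S3) it equals $R_n$, which proves the claim.

The maps which express that $R_\bullet$ is a groupoid object are maps between
finite flat $X^h$-stacks, and they are isomorphisms over $X_0$. By Nakayama's
lemma they are isomorphisms. Let $W$ be the fppf quotient of this groupoid.
Pulling back along the $T$-torsor $\Spec B\to X^h$ presents $W$ by a flat,
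finitely presented groupoid of affine schemes. So $W$ is algebraic
\cite[Tag 06FI]{Stacks}, and it satisfies (ii).

The morphism $R_\bullet\to X^{[\bullet]}$ induces $g\colon W\to Y$, which is
flat because $X^h\to Y$ is. Over $Z$, our groupoid is the \v{C}ech nerve of
$X_0\to Z$. This and the henselian property give (i). Finally,
$R_1\to X^h\times_YX^h$ is a morphism of pro-\'etale $X^{[1]}$-stacks, so it is
formally \'etale. It is the pullback of the diagonal of $g$ along a faithfully
flat morphism. This gives (iii).
\end{proof}

The morphism $g$ need not be representable. Condition (C) is what prevents its
fibers from having infinite cohomological dimension. The proof is an averaging
argument in the style of the Bruhat--Tits fixed point theorem.

\begin{proposition}\label{prop:tame}
In Proposition~\ref{prop:nbhd}, assume that $Y$ also satisfies \textup{(C)}.
Then $g_*$ has finite amplitude on sheaves.
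\end{proposition}

\begin{proof}
Let $N$ be the relative inertia of $g$, and let $U\to Y$ be an atlas. The stack
$W\times_YU$ is Noetherian, and its stabilizers are the fibers of $N$. These
are finite \'etale groups, and every point of $W$ has characteristic $0$ or
$p$. By \cite[Thm.~2.1]{HR} and flat base change, it suffices to show that $N$
has no element of order $p$ at a geometric point of characteristic $p$.

Suppose that it does, at a point $w$. Then $w$ does not lie over $Z$, but it
specializes to a point that does. So there are a discrete valuation ring $R$ of
characteristic $p$ and a morphism $\Spec R\to W$ which sends the generic point
to $w$ and the closed point into $g^{-1}(Z)$. Let $K$ be an algebraic closure
of the fraction field. Extend the valuation to $v\colon K^\times\to\QQ$, with
valuation ring $\overline R$. We obtain $\xi\in W(K)$ and $\gamma\in N_\xi(K)$
of order $p$.

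Let $\mathcal B$ be the set of isomorphism classes of extensions of $\xi$ to
$\overline R$ whose closed point lies over $Z$. It is non-empty, and $\gamma$
acts on it. We give it the structure of a convex set.

Choose a lift $x\in(\Spec B)(K)$ of $\xi$. Since $[\Spec B/T]\to W$ is finite,
each extension of $\xi$ lifts uniquely to an extension of the image of $x$ in
$[\Spec B/T]$. This identifies $\mathcal B$ with the set $\mathcal B_x$ of
those
\[
\lambda\in T(K)/T(\overline R)=X_*(T)\otimes\QQ
\]
such that $v(b(x))+\langle\lambda,\deg b\rangle\geq0$ for all homogeneous
$b\in B$, with strict inequality when $b$ lies in the ideal of the preimage of
$Z$. The set $\mathcal B_x$ is convex.

Let $x'$ be a second lift. Then $(x,x')$ is a $K$-point of the affine scheme
$\Spec B\times_W\Spec B$, whose quotient by $T\times T$ is finite over $W$. In
the same way, it identifies $\mathcal B$ with a convex subset of
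$X_*(T\times T)\otimes\QQ$. The two linear projections map this subset
bijectively onto $\mathcal B_x$ and $\mathcal B_{x'}$. Hence convex
combinations in $\mathcal B$ do not depend on the lift, and $\gamma$ preserves
them. The barycenter of a $\gamma$-orbit is therefore a fixed point.

Thus $\gamma$ extends to an automorphism of some $\overline R$-point of $W$
whose closed point lies over $Z$. The point and the automorphism are defined
over the valuation ring $R'$ of a finite subextension of $K$, and $R'$ is a
discrete valuation ring. Since $W$ has separated diagonal, $\gamma^p=1$ over
$R'$.

The image of $\gamma$ under $g$ is generically trivial, so it is trivial by
(C). That is, $\gamma\in N(R')$. But $N$ is unramified, and it is trivial over
$Z$. So the locus where $\gamma=1$ is open and contains the closed point of
$\Spec R'$. Hence $\gamma=1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:classification}}
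Suppose that $Y$ is $1$-affine. Then (A) holds by
Proposition~\ref{prop:affine}. By Lemma~\ref{lem:formal}(ii) and
Proposition~\ref{prop:bounded}, every Noetherian stack with a representable
morphism to $Y$ has bounded products. So (B) follows from Lemma~\ref{lem:Ga},
and (C) follows from Lemma~\ref{lem:nonsep}.

Conversely, assume (A), (B) and (C). By Theorem~\ref{thm:truncation}, it
suffices to show that $Y$ has bounded products. Let $V\subset Y$ be maximal
among the open substacks with bounded products, and suppose that $V\neq Y$.
After replacing $Y$ by an open substack that strictly contains $V$, we may
assume that $Z=(Y\setminus V)_\red$ is integral. We remain free to remove a
proper closed subset of $Z$.

If the generic point of $Z$ has characteristic zero, take $W=Y[1/m]$ as in
Lemma~\ref{lem:primes}, and shrink $Z$ so that $Z\subset W$. Then $W$ has
bounded products by Proposition~\ref{prop:bounded}(i).

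Otherwise, take $g\colon W\to Y$ as in Propositions~\ref{prop:nbhd} and
\ref{prop:tame}, and let $\pi\colon[\Spec B/T]\to W$ be the finite flat cover.
The functor $\pi_*\pi^*$ is tensor product with a vector bundle, and $\pi_*$ is
conservative and preserves products. Hence $\pi^*$ preserves products. It is
also $t$-exact and conservative. Products of graded $B$-modules are exact, so
$W$ has bounded products.

In both cases, Lemma~\ref{lem:gluing} shows that $Y$ has bounded products. This
contradicts the maximality of $V$. \qed

\section{Applications and examples}\label{sec:applications}

We record the main special cases of the classification, a tensor product
formula, and an example that shows the effect of condition (C). Stacks are
again allowed to be derived.

\subsection{Characteristic zero}

\begin{corollary}\label{cor:Gaitsgory}
A Noetherian stack $Y$ over $\QQ$ is $1$-affine if and only if its stabilizers
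are affine. In that case $\QCoh(Y)$ is dualizable.

In particular, over a field of characteristic zero, every quasi-compact stack
that is locally almost of finite type and has affine diagonal is $1$-affine.
\end{corollary}

\begin{proof}
Conditions (B) and (C) are empty. Apply Theorems~\ref{thm:classification} and
\ref{thm:truncation}.
\end{proof}

This corollary does not need the local structure theory of
\S\ref{sec:classification}. It already follows from
Theorem~\ref{thm:truncation}, Proposition~\ref{prop:bounded}(i) and the
finiteness of cohomological dimension (\cite[Thm.~1.4.2]{DG},
\cite[Thm.~2.1]{HR}). It applies to all QCA stacks in the sense of \cite{DG}.

\subsection{Separated diagonal}

\begin{corollary}
A Noetherian stack with separated diagonal is $1$-affine if and only if its
stabilizers are affine and, at every geometric point of positive
characteristic, have a torus as reduced identity component.
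\end{corollary}

\begin{proof}
Two sections of a separated algebraic space over a discrete valuation ring are
equal if they agree generically. So (C) holds.
\end{proof}

\subsection{Tensor products}
The following formula was proved for perfect stacks in \cite{BFN}, and under
truncatedness assumptions in \cite[Thm.~1.0.6]{Ste23}.

\begin{corollary}
Let $X\to Y\leftarrow Y'$ be morphisms of stacks. If $Y$ and $Y'$ are
Noetherian and satisfy \textup{(A)}, \textup{(B)} and \textup{(C)}, then
\[
\QCoh(X)\otimes_{\QCoh(Y)}\QCoh(Y')\simeq\QCoh(X\times_YY').
\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:formal}(i), the functor $\Loc$ for $Y'$ sends the left-hand
side to the pushforward of $\unit$ along $X\times_YY'\to Y'$. Since $Y'$ is
$1$-affine, taking global sections gives the claim.
\end{proof}

\subsection{A non-separated example}

\begin{example}\label{ex:DM}
Let $R$ be a discrete valuation ring and $p$ a prime. The constant group scheme
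$\ZZ/p$ over $R$ has an open subgroup with full generic fiber and trivial
special fiber. Let $E$ be the quotient. It is an \'etale group scheme with
trivial generic fiber and special fiber $\ZZ/p$.

The Deligne--Mumford stack $BE$ satisfies (A) and (B). It satisfies (C) if and
only if $R$ does not have characteristic $p$. So $BE$ is $1$-affine for
$R=\ZZ_p$. For $R=\mathbb F_p[[t]]$ it is not $1$-affine, and $\QCoh(BE)$ is
not dualizable.

On the other hand, let $R'$ be the valuation ring of a totally ramified cyclic
extension of $\mathbb F_p((t))$ of degree $p$. The stack $[\Spec R'/(\ZZ/p)]$
has finite diagonal, so it is $1$-affine. It has the same points and the same
stabilizers as $BE$ over $\mathbb F_p[[t]]$. Thus no condition on stabilizers
alone can characterize $1$-affineness.
\end{example}

\end{document}
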